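\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand\R{\mathbf R}
\newcommand\C{\mathbf C}
\newcommand\I{\sqrt{-1}}
\newcommand\Q{\mathcal Q}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newtheorem*{introtheorem}{Classification Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Compact Dupin hypersurfaces]{Compact Dupin hypersurfaces with four principal curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Isoparametric hypersurfaces in $S^n$ with four principal curvatures have been
classified by Cecil, Chi and Jensen, Immervoll, and Chi. A recent preprint
extends the classification to compact proper Dupin hypersurfaces with constant
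Lie curvature. In this paper we remove the hypothesis on the Lie curvature, and
classify all compact proper Dupin hypersurfaces with four principal curvatures,
for all multiplicities. Up to a Lie sphere transformation, each is cut out by an
explicit deformation of a Cartan-M\"unzner quartic, whose parameters are
quadrics containing the focal submanifolds. In particular, each is diffeomorphic
to an isoparametric hypersurface. The list contains new families with
arbitrarily many parameters.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface $M$ of the sphere $S^n$ is \textit{proper Dupin} if the number
$g$ of its distinct principal curvatures is constant and each principal
curvature is constant along its own curvature surfaces. The basic examples are
the \textit{isoparametric} hypersurfaces, whose principal curvatures are
constant on all of $M$. By M\"unzner~\cite{Mu}, these have $g=1,2,3,4$ or $6$,
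and they are level sets of a form $F$ of degree $g$, the Cartan-M\"unzner
polynomial.

For $g=4$ there are two multiplicities $m_1\le m_2$. Extending work of Ozeki and
Takeuchi~\cite{OT}, Ferus, Karcher and M\"unzner~\cite{FKM} obtained infinitely
many isoparametric examples from Clifford systems. Cecil, Chi and
Jensen~\cite{CCJ} proved that an isoparametric hypersurface is of this FKM-type
if $m_2\geq 3m_1-1$, a bound which became $2m_1-1$ in the published version (see
also Immervoll~\cite{Im}). The cases then left open by the theorem of
Stolz~\cite{St} were settled by Chi~\cite{Chi}. Thus \textit{an isoparametric
hypersurface with $g=4$ is of FKM-type, or belongs to one of two homogeneous
families with multiplicities $(2,2)$ and $(4,5)$.}

Much less has been known about compact proper Dupin hypersurfaces. These are
studied up to Lie sphere transformations, which preserve the Dupin
condition~\cite{Pi}. Thorbergsson~\cite{Th} showed that again $g=1,2,3,4$ or $6$.
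For $g\le3$ they are Lie equivalent to isoparametric hypersurfaces, by results
of Cecil and Ryan and of Miyaoka (see~\cite{CR}). For $g=4$ this is false. The
counterexamples of Pinkall and Thorbergsson~\cite{PT} and of Miyaoka and
Ozawa~\cite{MO} are detected by the \textit{Lie curvature}, the cross-ratio of
the principal curvatures, which fails to be constant. Cecil, Chi and Jensen
conjectured that this is the only obstruction, and obtained a result in this
direction when one multiplicity is $1$~\cite{CCJ2}. A proof of their conjecture,
in both its compact and its local form, is given in the recent
preprint~\cite{Lie}. This leaves open the classification when the Lie curvature
is not constant (see~\cite{Ce} for a survey). We solve that problem here for
$g=4$.

For a symmetric matrix $A$, write $A[x]=Ax\cdot x$. Let $F$ be the
Cartan-M\"unzner polynomial, taken with either sign, of an isoparametric family
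in $S^n$ with $g=4$. Let $M_\pm=S^n\cap F^{-1}(\pm1)$ be its focal submanifolds,
and put $\Phi=\frac12(|x|^4-F)$. We call $(F,U,P,c)$ \textit{admissible} if $U$
and $P$ are real symmetric matrices and $c$ is a real number such that
\begin{enumerate}
\item[(a)] $U[x]=0$ on $M_-$, and $B=I-U^2$ is positive definite;
\item[(b)] $P[x]=0$ on $M_+$, and either $P^2=I$, $c>0$, or $P=0$, $c=0$.
\end{enumerate}
For $x\in\R^{n+1}$ and $z\in\C$ define
\begin{equation}\label{G}
\begin{gathered}
q_1=U[x]+\re z^2,\qquad q_2=\big((B+c^2)^{1/2}P\big)[x]+c\im z^2,\\
G(x,z)=\Phi(B^{1/4}x)-P[B^{1/4}x]^2+q_2^2-q_1^2,
\end{gathered}
\end{equation}
and let
\[
M(F,U,P,c)=\{x\in S^n: G(x,e^{\I t})=0\},
\]
where $t=\frac12\arctan c+\delta$ and $\delta>0$ is small. The choice of
$\delta$ does not affect the Lie equivalence class.

\begin{introtheorem}
For admissible data, $M(F,U,P,c)$ is a compact, connected proper Dupin
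hypersurface with four principal curvatures. Conversely, every compact,
connected proper Dupin hypersurface embedded in $S^n$ with four principal
curvatures is Lie equivalent to some $M(F,U,P,c)$.
\end{introtheorem}

There is no hypothesis on the multiplicities or on the Lie curvature. Letting
$U$ and $c$ tend to zero deforms $M(F,U,P,c)$, through proper Dupin
hypersurfaces, into a level set of $F$. Hence every hypersurface in the theorem
is diffeomorphic to an isoparametric one. Our proof neither uses nor replaces
the isoparametric classification, which supplies the list of the possible $F$.
The examples of~\cite{PT} occur with $c=0$ and $U^2$ scalar. Other choices give
new examples, among them families with arbitrarily many Lie invariant
parameters, and deformations of the homogeneous families $(2,2)$ and $(4,5)$
(Example~\ref{examples}).

Here is a plan of the proof. The points of $M$ correspond to lines on the Lie
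quadric, and these sweep out a singular hypersurface $H$, described in \S2. In
\S3 we show that a critical point of the Lie curvature produces a quadric
surface containing eight of the lines, arranged as a $4\times4$ grid. To each of
the sixteen nodes belongs a principal space. In \S4 we take the critical point
to be an extremum. The sign of the Hessian then forces the principal spaces at
the black nodes of the checkerboard to be orthogonal to those at the white
nodes. In \S5 we extend the equation of the grid to a quartic equation for $H$,
which plays the part of M\"unzner's polynomial. In \S6 we expand this quartic
and substitute it into its differential equation, as Ozeki and
Takeuchi~\cite{OT} did with $F$. The checkerboard property removes the odd
terms, and the form~\eqref{G} follows. In \S7 we show that the parameters
in~\eqref{G} can be varied without losing the Dupin property. This gives both
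halves of the theorem in \S8.

\section{Focal submanifolds in the Lie quadric}

Give $V=\R^{n+1}\oplus\C$ the quadratic form $Q(x,z)=|x|^2-|z|^2$, with bilinear
form $\langle\ ,\ \rangle$. Gradients on $V$ are taken with respect to it. The
Lie quadric $\Q\subset \mathbf P(V)$ is defined by $Q=0$, and Lie sphere
transformations are induced by $O(V)$. The map $(x,t)\mapsto[x,e^{\I t}]$ is a
covering of $\Q$ by the Lorentzian cylinder $S^n\times\R$. The null geodesics
are the lines of $\Q$, which we also regard as null planes in $V$. For
polynomials, $A\equiv A'$ means that $A=A'$ on the cone $Q=0$.

Throughout, $M\subset S^n$ is a compact, connected, embedded proper Dupin
hypersurface with $g=4$ and unit normal $\nu$. It is real analytic, by
\cite{CCJ3}. Write its principal curvatures as $\cot\theta_j$, with
$0<\theta_1<\dots<\theta_4<\pi$ and $\theta_{j+4}=\theta_j+\pi$. Let
$\mathcal T_j$ be the principal distributions, and $m_j$ their ranks. For
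$p\in M$ the vectors
\[
y(p,t)=(\cos t\,p+\sin t\,\nu(p),\ e^{\I t})
\]
trace out a line $L_p$. We call these the \textit{lines of $M$}, and their union
$H\subset\Q$ the \textit{front} of $M$. The \textit{curvature spheres} are
$K_j(p)=y(p,\theta_j(p))$. For $Y\in\mathcal T_l$,
\begin{equation}\label{dK}
dK_j(Y)=\frac{\sin(\theta_l-\theta_j)}{\sin\theta_l}\,Y
+d\theta_j(Y)\,\partial_ty(p,\theta_j).
\end{equation}
We use the following standard facts (\cite[Chapter 2]{CR}; see also
\cite[Lemma~3.2]{TTZ}). The leaves of $\mathcal T_j$ are round spheres. The map
$K_j$ induces a spacelike immersion of the compact leaf space into $\Q$, whose
image $N_j$ has codimension $m_j+2$. As $p$ runs over a leaf, $L_p$ runs once
over all the null normals of this immersion at the corresponding point. Note
also that the principal spaces decompose $L_p^\perp/L_p$ orthogonally, and that
by~\eqref{dK} the tangent space of $N_j$ projects onto the sum of those other
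than the $j$th. We call the points of the $N_j$ \textit{focal}.

Part (a) of the next lemma is due to Tang, Tao and Zhou~\cite[Lemma~2.3]{TTZ},
and part (c) is a form of Thorbergsson's tautness theorem~\cite{Th}. We include
a proof.

\begin{lemma}\label{front}
{\rm(a)} The image $\Gamma_j\subset S^n\times\R$ of
$\{(p,t):\theta_j(p)\le t\le\theta_{j+1}(p)\}$ is the graph of a $1$-Lipschitz
function $t_j$ on $S^n$, and $t_j<t_{j+1}$ on a dense open set.

{\rm(b)} The $N_j$, $1\le j\le4$, are embedded and disjoint. Distinct lines of
$M$ can meet only at a curvature sphere of both. Away from the $N_j$, the front
is an analytic hypersurface. Near $N_j$ it is the union of the null normals.

{\rm(c)} A line of $\Q$ which is not a line of $M$ meets $H$ in four points,
focal points being counted twice.
\end{lemma}

\begin{proof}
In the domain in (a), collapse the leaves of $\mathcal T_j$ at one end and those
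of $\mathcal T_{j+1}$ at the other. The resulting compact connected space maps
to $S^n$, by a local diffeomorphism at interior points. Near an end it is a
bundle of half-cones of null normals, given in tubular coordinates by
$\xi_0=\pm|\xi'|$, where $(\xi_0,\xi')$ are orthonormal normal coordinates. As
$\partial_t$ has timelike normal component, $\xi_0\mp|\xi'|$ is strictly
monotone in $t$ there. So the map to $S^n$ is a local homeomorphism, hence a
homeomorphism. The function $t_j$ so defined has $|\nabla t_j|=1$ off
submanifolds of codimension at least $2$, and is therefore $1$-Lipschitz.

Along a null geodesic $(x(t),t)$ the function $t-t_j(x(t))$ is nondecreasing and
onto $\R$. Thus the geodesic meets $\Gamma_j$ in a point or a segment. For $L_p$
this segment is exactly $\theta_j\le t\le\theta_{j+1}$, because at either end
$L_p$ passes to the opposite half-cone. Hence a curvature sphere of $L_p$ lies
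on exactly two of the $\Gamma_j$, and any other point of $L_p$ on exactly one.
With the injectivity just proved, this gives (b) and the rest of (a). A null
segment in $\Gamma_j$ contains nonfocal points, and at these the only null
direction tangent to $H$ is that of a line of $M$. This gives (c).
\end{proof}

Every form on $V$ is congruent to a unique sum
$a_0(x)+\sum_{k>0}\re(a_k(x)z^k)$. We call the largest $k$ that occurs its
\textit{$z$-degree}.

\begin{lemma}\label{division}
A form of $z$-degree less than $4$ which vanishes on $H$ is $\equiv0$. If a
quartic $G\not\equiv0$ vanishes on $H$, then $H$ is its zero set in $\Q$, and
every form vanishing on $H$ is congruent to a multiple of $G$.
\end{lemma}

\begin{proof}
For generic $x\in S^n$, a form vanishing on $H$ becomes a Laurent polynomial in
$z=e^{\I t}$ with the eight distinct roots $e^{\I t_j(x)}$. This proves the
first statement. It follows that the coefficient of $z^4$ in $G$ is a nonzero
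constant. So these are all the roots of $G$, and by continuity this holds for
every $x$. By subtracting complex multiples of $G$ we can reduce any form to one
in which only the exponents $-4,\dots,3$ occur. If it has eight roots it is zero,
and we take real parts.
\end{proof}

Both lemmas hold, with the same proofs, for every Lie image of $H$. Indeed, the
angles $\theta_j$ remain globally defined, since each element of $O(V)$ can be
joined to $O(n+1)\times O(2)$, and we never used that $t=0$ is nonfocal.

\section{Critical points of the Lie curvature}

For four points $v_0,\dots,v_3$ in cyclic order on a projective line, let
\[
\psi=\frac{(v_1-v_0)(v_3-v_2)}{(v_2-v_0)(v_3-v_1)}\in(0,1).
\]
Applied to the curvature spheres, this defines the Lie curvature
$\psi:M\to(0,1)$. Any other cyclic labelling gives $\psi$ or $1-\psi$. We fix a
point $p_0$ at which $|\psi-\frac12|$ is largest. It is a critical point of
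$\psi$.

\begin{proposition}\label{grid}
There is an orthogonal splitting $V=V_0\oplus E$, with $V_0$ of signature
$(2,2)$, such that the surface
$\Q_0=\Q\cap\mathbf P(V_0)\cong\R P^1\times\R P^1$ contains four rows $u=u_i$ and
four columns $v=v_j$, $0\le i,j\le3$, with the following properties.

{\rm(a)} All eight are lines of $M$, one row is $L_{p_0}$, and their curvature
spheres are the nodes $k_{ij}=(u_i,v_j)$.

{\rm(b)} The tangent space of the focal submanifold at $k_{ij}$ is represented by
a subspace of $E$. If $E_{ij}$ is its orthogonal complement in $E$, then
$E=\bigoplus_jE_{ij}$ for each $i$ and $E=\bigoplus_iE_{ij}$ for each $j$, and
these sums are orthogonal.
\end{proposition}

\begin{proof}
Let $Y\in\mathcal T_l$ at $p_0$. Since $d\psi(Y)=0$, the numbers $d\theta_j(Y)$
are the values at the $\theta_j$ of a unique projective vector field, that is, of
a combination of $1$, $\cos2t$ and $\sin 2t$. By the Dupin condition it vanishes
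at $\theta_l$, so it has the form
\[
\frac{\sin(\theta_l-t)}{\sin\theta_l}\,(b\cos t-a\sin t).
\]
Put $\tilde Y=Y+a\,y(p_0,0)+b\,y(p_0,\pi/2)$. By~\eqref{dK}, each $dK_j(Y)$ is a
multiple of $\tilde Y$ modulo $K_j$. The vectors $\tilde Y$ span a positive
definite space $E\subset L_{p_0}^\perp$ of dimension $n-1$. Let $V_0=E^\perp$,
and regard $L_{p_0}$ as a row of $\Q_0$.

The four columns through the curvature spheres of $L_{p_0}$ are null normals of
the focal submanifolds, and so are lines of $M$. Let $(u_i,v_0)$ be the
curvature spheres of one column. The row $u=u_i$ contains four points of $H$, of
which at least one is focal. By Lemma~\ref{front}(c) it is a line of $M$, and
Lemma~\ref{front}(b) completes the proof of (a). The tangent space at $k_{ij}$ is
orthogonal to both lines through $k_{ij}$, so it lies in $E$ modulo $k_{ij}$. For
each of the eight lines $L$ we have $L^\perp/L\cong E$, and the $E_{ij}$ along
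$L$ are its principal spaces. This proves (b).
\end{proof}

Let $\Pi_{ij}$ be the orthogonal projection of $E$ onto $E_{ij}$. Indices are in
cyclic order and are read modulo $4$.

\section{Second fundamental forms of the focal submanifolds}

Choose coordinates on $V_0$ with $Q=y_0y_3-y_1y_2$ and with $y_0\ne0$ at the
nodes. In the chart $(u,v,e)\mapsto[1,u,v,uv-|e|^2;e]$, $e\in E$, the lines of
$\Q$ are the null lines of the metric $|de|^2-du\,dv$. Label the grid so that
$u_0<\dots<u_3$ and $v_0<\dots<v_3$, and set
\begin{gather*}
f(u)=\prod_i(u-u_i),\qquad g(v)=\prod_j(v-v_j),\\
W_i=\sum_jv_j\Pi_{ij},\qquad A_{ij}=\sum_{h\ne i}\frac{\Pi_{hj}}{u_i-u_h}.
\end{gather*}

\begin{lemma}\label{hessian}
The four symmetric operators
\[
\mathcal H_i=\sum_l\frac{(v_l-W_i)A_{il}(v_l-W_i)}{g'(v_l)}
\]
are all positive semidefinite, or all negative semidefinite.
\end{lemma}

\begin{proof}
A line of $M$ near the row $u=u_i$ has direction $(|w|^2,1,w)$ for some $w\in E$.
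Here $w$ is a local coordinate on $M$, since the point at infinity of the row is
not focal. A principal variation of the row is affine in $v$, takes values in
some $E_{ij}$ modulo the row, and vanishes at $v_j$. Also, all variations are
orthogonal to the line, so that $du=2w\cdot de$ for fixed $v$. Hence the line with
coordinate $w$ is
\[
e=(v-W_i)w+O(|w|^2),\qquad u=u_i+(v-W_i)[w]+O(|w|^3).
\]
Let its curvature spheres be at $v=v_j(w)$. By Proposition~\ref{grid}(b),
$v_j(w)=v_j+O(|w|^2)$. Taking $w\perp E_{ij}$, we find that on the focal
submanifold through $k_{ij}$,
\[
u-u_i=\sum_{l\ne j}\frac{|\Pi_{il}e|^2}{v_j-v_l}+O(|e|^3).
\]
The same argument for the column gives $v-v_j=A_{ij}[e]+O(|e|^3)$ there. Thus,
for all $w$,
\[
v_j(w)=v_j+A_{ij}[(v_j-W_i)w]+O(|w|^3).
\]
The differential of $\psi$ at $(v_0,\dots,v_3)$ is a nonzero multiple of
$\sum dv_j/g'(v_j)$, because both annihilate the vector fields $1,v,v^2$. So the
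Hessian of $\psi(v_0(w),\dots,v_3(w))$ at $w=0$ is $\mathcal H_i$, up to a nonzero
factor independent of $i$. The four rows have the same cross-ratio, and one of
them is $L_{p_0}$. By the choice of $p_0$, these four functions all have a
maximum at $w=0$, or all have a minimum.
\end{proof}

An array of projections such as $(\Pi_{ij})$ is known as a magic unitary. The
operators $a$ in the next proof are its Fourier coefficients over the Klein
four-group, which appear in the work of Banica and Bichon~\cite{BB}.

\begin{proposition}\label{checker}
There is an orthogonal splitting $E=E_+\oplus E_-$ such that $E_{ij}\subset E_+$
for $i+j$ even and $E_{ij}\subset E_-$ for $i+j$ odd. Consequently
$\Pi_{ij}+\Pi_{i,j+2}$ is the projection onto $E_\pm$, and
$\Pi_{i+2,j+2}=\Pi_{ij}$.
\end{proposition}

\begin{proof}
Split $E$ orthogonally into irreducible subspaces for the $\Pi_{ij}$, and
restrict all operators to one such subspace $E'$. We must show that the nonzero
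$\Pi_{ij}$ all have the same parity $i+j$. Suppose that they do not.

A \textit{pairing} is one of the three partitions of $\{0,1,2,3\}$ into two
pairs. Let $\alpha,\beta$ be pairings, with $\{i,h\}\in\alpha$ and
$\{j,l\}\in\beta$. Since the rows and columns of $(\Pi_{ij})$ sum to $I$, the
operator
\[
a=\Pi_{ij}+\Pi_{il}+\Pi_{hj}+\Pi_{hl}-I
\]
depends, up to sign, only on $\alpha$ and $\beta$. For $w\in E_{ij}$ we have
$aw=\Pi_{hl}w\in E_{hl}$. It follows that $a^2$ preserves all sixteen spaces, and
so equals a scalar $\rho_{\alpha\beta}$ on $E'$. Thus
\begin{equation}\label{rho}
|\Pi_{hl}w|^2=\rho_{\alpha\beta}|w|^2\quad(w\in E_{ij}\cap E'),
\qquad \sum_\alpha\rho_{\alpha\beta}=1.
\end{equation}
For $\alpha=\{\{i,h\},\{i',h'\}\}$ put $r_\alpha=u_iu_h+u_{i'}u_{h'}$. Define
$s_\beta$ in the same way from the $v_j$, and let
$d_\beta=\prod_{\beta'\ne\beta}(s_\beta-s_{\beta'})$. Then $\sum1/d_\beta=0$, and
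direct expansion gives
\[
\frac{f'(u_i)}{u_i-u_h}=r_\alpha+2u_i^2-u_i\sum_ku_k,\qquad
\frac{(v_l-v_j)^2}{g'(v_l)}=-\frac{g'(v_j)}{d_\beta}.
\]
With~\eqref{rho} we obtain, for $w\in E_{ij}\cap E'$,
\[
\mathcal H_i[w]=-\frac{g'(v_j)}{f'(u_i)}\,\kappa\,|w|^2,\qquad
\kappa=\sum_{\alpha,\beta}\frac{\rho_{\alpha\beta}\,r_\alpha}{d_\beta}.
\]
The quotient $g'(v_j)/f'(u_i)$ has the sign $(-1)^{i+j}$. Since both parities
occur, Lemma~\ref{hessian} gives $\kappa=0$. So each $\mathcal H_i$ is
semidefinite with zero diagonal blocks, and therefore vanishes on $E'$.

Now let $\{j,j',l,l'\}=\{0,1,2,3\}$, $w\in E_{ij}\cap E'$ and
$w'\in E_{ij'}\cap E'$. Then
\[
0=\mathcal H_iw\cdot w'=\frac{(A_{il}-A_{il'})w\cdot w'}{v_l-v_{l'}}.
\]
Also $(A_{il}+A_{il'})w\cdot w'=0$, because $\sum_kA_{ik}$ is scalar and
$A_{ij}w=A_{ij'}w'=0$. Hence every $A_{il}$ commutes with every $\Pi_{ij}$ on
$E'$. The spectral projections of $A_{il}$ are the $\Pi_{hl}$. Thus all sixteen
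projections commute on $E'$, and $E'$ is a line contained in
$\bigcap_iE_{i,\pi(i)}$ for some permutation $\pi$.

In this case $\rho_{\alpha\beta}$ is $1$ if $\pi\alpha=\beta$ and $0$ otherwise.
The equation $\kappa=0$ is the vanishing of a second divided difference, and says
that $r_\alpha$ is an affine function of $s_{\pi\alpha}$. The three $r_\alpha$ are
distinct, and the middle one belongs to the pairing $\{\{0,2\},\{1,3\}\}$. The same
is true of the $s_\beta$. So $\pi$ preserves this pairing, and $i+\pi(i)$ has
constant parity. This is a contradiction.
\end{proof}

\section{The quartic polynomial}

The grid is a curve of bidegree $(4,4)$ on $\Q_0$. It is therefore cut out by a
quartic form on $V_0$.

\begin{proposition}\label{quartic}
This form extends to a quartic $G$ on $V$ which vanishes on $H$ and has no terms
linear in $e$.
\end{proposition}

\begin{proof}
At a nonfocal point of a line $L$ of the grid, the front is smooth, with tangent
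space given by $L\oplus E$. So $e$ and a coordinate on $L$ are coordinates on
$H$. The extension independent of $e$ vanishes on $H$ to order $2$ along the grid.
Suppose that an extension $G$ vanishes to order $d\ge2$, and let $\Omega(y;e)$ be
the Taylor term of $G|_H$ of degree $d$ in $e$. It is homogeneous of degree $4-d$
in $y\in L$. It is also rational in $y$, with poles at most at the nodes. Indeed,
on the lines of $M$ near $L$ the function $G$ is a quartic in $y$, and the change
from the coordinate $w$ of \S4 to $e$ only introduces the denominators $v-v_j$
(or $u-u_i$, for a column).

Near $k_{ij}$ the front has an analytic equation $h=0$, where $h$ is the
Lorentzian square of the normal vector in a tubular neighborhood. The function
$h(u,v,0)$ is a unit times $(u-u_i)(v-v_j)$. Suppose that $G=\Omega'(u,v;e)$
modulo the ideal $(h)+(e)^{d'+1}$, where $\Omega'$ is a form of degree $d'\le d$
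in $e$ with analytic coefficients. On the two lines, $\Omega'$ is the Taylor term
of $G|_H$ of degree $d'$. If $d'<d$, its coefficients are therefore divisible by
$h(u,v,0)$, and we can increase $d'$ by one. Starting at $d'=0$ we reach $d'=d$.
So $\Omega$ has no poles, and its values on a row and a column agree at their node.

If $d>4$, then $\Omega$ has negative degree in $y$, and is zero. If $d\le4$,
interpolate $\Omega$ on $5-d$ rows by a form of bidegree $(4-d,4-d)$. This form
agrees with $\Omega$ on each column, since it does so at $5-d$ nodes, and then on
each row for the same reason. It is the restriction of a form of degree $4-d$ on
$V_0$. So we may subtract from $G$ a quartic of degree $d$ in $e$ and raise the
order of vanishing. In the end $G|_H$ vanishes to infinite order, hence
identically, by analyticity.
\end{proof}

Call a quartic $G\not\equiv0$ \textit{normalized} if its gradient $X=\nabla G$
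satisfies the eikonal equation
\begin{equation}\label{eikonal}
\langle X,X\rangle=Q\,R
\end{equation}
for some quartic $R$. For the quartic of Proposition~\ref{quartic} we have
$X(L_p)\subset L_p$, since the tangent space of the cone over $H$ at a nonfocal
point is $L_p^\perp$. By Lemma~\ref{division}, $\langle X,X\rangle\equiv16bG$ for a
quadratic form $b$, which has no terms linear in $e$. Replacing $G$ by $G-bQ$
subtracts $16bG$ from $\langle X,X\rangle$ on the null cone. So we may assume that
$G$ is normalized. The same computation shows that congruent normalized quartics
differ by a constant multiple of $Q^2$.

For any normalized quartic, let $Z\subset\Q$ be its zero set and let $S=dX$. A
point $k$ of $Z$ is singular if and only if $X(k)=\epsilon k$ for some number
$\epsilon$. Call a line $L$ \textit{invariant} if $X(L)\subset L$. Such a line lies
in $Z$, and the singular points on it are the zeros of the binary quartic
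$\phi_L(y)=\det(y,X(y))$.

\begin{lemma}\label{lines}
{\rm(a)} A regular point of $Z$ lies on exactly one invariant line.

{\rm(b)} If $L$ is invariant and $\phi_L$ is not identically zero, then
$X|_L=\frac14(-\partial_2\phi_L,\partial_1\phi_L)$. At a singular point $k\in L$,
the operator $S(k)$ acts on $L/k$ as $-3\epsilon$.

{\rm(c)} Let $k$ be singular with $\epsilon\ne0$. Near $k$, the function $G|_\Q$
lies in the square of the ideal of its partial derivatives. Its Hessian
$S(k)-\epsilon$ on $k^\perp/k$ is $-4\epsilon$ times a self-adjoint projection.
\end{lemma}

\begin{proof}
By~\eqref{eikonal}, $SX=Ry$ on the null cone. The flow of $X$ preserves the set
$Q=G=0$, since $\dot Q=8G$ and $\dot G=QR$. There $\ddot y=Ry$, so the orbit of $y$
stays in the null plane spanned by $y$ and $X(y)$. By homogeneity this plane is
invariant, which proves (a).

On an invariant line, $X\phi_L=\det(y,SX)=0$. So $X$ is proportional to the
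Hamiltonian field of $\phi_L$, and Euler's identity gives the factor. In
particular $S|_L$ has trace zero, while $S(k)k=3\epsilon k$. This proves (b).

For (c), take a null $k^*$ with $\langle k,k^*\rangle=1$, and use the flat chart
$y=k+w-\frac12Q(w)k^*$, $w\perp k,k^*$. For $\bar G(w)=G(y)$,
equation~\eqref{eikonal} reads
$\langle\nabla\bar G,\nabla\bar G\rangle=-8\langle X,k^*\rangle\bar G$. The factor
on the right is $-8\epsilon$ at $w=0$. Both statements follow, the second by
comparing quadratic terms.
\end{proof}

\begin{lemma}\label{nonzero}
For the normalized quartic of $M$, the zeros of each $\phi_{L_p}$ are exactly the
four curvature spheres, and $X(y)\ne0$ for every null vector $y\neq0$.
\end{lemma}

\begin{proof}
The curvature spheres are singular points, by Lemma~\ref{front}(b). The form
$\phi_{L_p}$ is nonzero for $p=p_0$, hence on a dense set. So the formula for
$X|_L$ in Lemma~\ref{lines}(b) holds on all lines of $M$. For each $p$, either
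$\phi_{L_p}$ has four simple zeros and $X$ has no zero on $L_p\setminus\{0\}$, or
$X$ vanishes on $L_p$. Which case occurs can be read off at any one curvature
sphere. So the closed set of $p$ of the second kind is a union of leaves of each
$\mathcal T_j$. As these distributions span $TM$, the set is also open, hence
empty. Off $H$ we have $\langle X,y\rangle=4G\ne0$.
\end{proof}

\section{Consequences of the eikonal equation}

Identify $V_0$ with $\{(\xi,z)\in\C^2\}$, where $Q=|\xi|^2-|z|^2$. Its null vectors
are $(\sigma\bar\tau,\sigma\tau)$ with $\sigma,\tau\in\C$, and
$SL_2(\R)\times SL_2(\R)$ acts isometrically through $\sigma$ and $\tau$. The pairs
$u_0,u_2$ and $u_1,u_3$ separate each other, and likewise for the $v_j$. So we can
choose the identification in such a way that
\[
k_{ij}=(\sigma_i\bar\tau_j,\sigma_i\tau_j),\qquad
\sigma_{i+2}=\pm\I\,\sigma_i,\quad\tau_{j+2}=\pm\I\,\tau_j,
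\]
with $|\sigma_i|=|\tau_j|=1$. After a Lie transformation, $x=(\xi,e)$ and $z$ are
the standard coordinates of $V$. Write $D_A$ for differentiation along the linear
vector field $Ax$, and put $J_{ij}=\Pi_{ij}-\Pi_{i,j+2}$.

\begin{lemma}\label{expansion}
After rotating $z$ and multiplying $G$ by a constant,
\begin{equation}\label{fourier}
G\equiv\tilde G=\tfrac14\re z^4+\re(T[x]z^2)+2\re(\gamma(e)z)+a(x),
\end{equation}
where $T$ is a complex symmetric matrix, $\gamma$ is a complex cubic and $a$ is a
real quartic. The matrix $T$ preserves $E\otimes\C$, and is there a linear
combination of the $J_{ij}$. The cubics $\gamma_{ij}=\re(\sigma_i\tau_j\gamma)$
satisfy $D_{\Pi_{ij}}\gamma_{ij}=\gamma_{ij}$.
\end{lemma}

\begin{proof}
Write $G=G_0+G_2+G_3+G_4$, where $G_d(y;e)$, $y\in V_0$, has degree $d$ in $e$. The
isometries of $V_0$ given by $\sigma\mapsto\I\,\sigma$ and by $\tau\mapsto\I\,\tau$
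preserve $G_0$ on the null cone. They have finite order and $G_0$ is normalized on
$V_0$, so they preserve $G_0$ exactly. Hence $G_0$ is even in $z$ and has no term
$z^3\bar z$. Also, the numbers $\epsilon_{ij}\ne0$ defined by
$X(k_{ij})=\epsilon_{ij}k_{ij}$ depend only on $i$ and $j$ modulo $2$.

The Hessian of $G|_\Q$ at $k_{ij}$ annihilates the tangent space of the focal
submanifold. By Lemma~\ref{lines}(b) it is $-4\epsilon_{ij}$ on the null normals,
which span the normal space. Therefore
\begin{equation}\label{G2}
G_2(k_{ij};e)=\tfrac12\epsilon_{ij}(I-4\Pi_{ij})[e].
\end{equation}
The map $z\mapsto-z$ takes $k_{ij}$ to $\pm k_{i+2,j+2}$. By
Proposition~\ref{checker}, the part of $G_2$ which is odd in $z$ vanishes at the
sixteen nodes. It then vanishes on $\Q_0$, and being odd it is zero. So the only
terms of $G$ which are odd in $z$ are $G_3((0,z);e)=2\re(\gamma(e)z)$. The
coefficient of $z^4$ is nonzero by Lemma~\ref{division}, and~\eqref{fourier}
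follows. Since $G$ has no terms linear in $e$, the matrix $T$ preserves
$E\otimes\C$.

Apart from multiples of $|z|^2$ and $|\xi|^2$, we have
$G_2=\re(T[e]z^2+T'[e]\xi^2)$ for some $T'$. By~\eqref{G2},
$\re(\sigma_i^2\tau_j^2T+\sigma_i^2\bar\tau_j^2T')=-\epsilon_{ij}J_{ij}$ on $E$.
The four equations with $i,j\in\{0,1\}$ can be solved for $T$, since
$\sigma_0^2,\sigma_1^2$ are independent over $\R$, and so are $\tau_0^2,\tau_1^2$.

Finally, \eqref{eikonal} shows that $R$ has no terms linear in $e$. So the terms
of~\eqref{eikonal} which are cubic in $e$ give, for null $y\in V_0$,
\[
\langle\nabla_yG_0,\nabla_yG_3\rangle+\nabla_eG_2\cdot\nabla_eG_3=0.
\]
At $y=k_{ij}$ this is $4\epsilon_{ij}(G_3-D_{\Pi_{ij}}G_3)=0$. Comparing with the
same equation at $k_{i+2,j+2}$ gives the last statement.
\end{proof}

By Lemma~\ref{division},
\[
|\nabla_x\tilde G|^2-4|\partial_z\tilde G|^2\equiv16\,b\,\tilde G
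\]
for a real quadratic form $b$. The left side has $z$-degree at most $4$, so we may
take $b=b(x)$. The coefficients of $z^4$, $z^3$ and $z^2$ give
\begin{align}
2b&=T^2[x],\label{w4}\\
D_T\gamma&=\bar\gamma,\label{w3}\\
D_Ta+\tfrac12\nabla\gamma\cdot\nabla\gamma&=|x|^2\,\bar T[x]+2\,T^2[x]\,T[x].
\label{w2}
\end{align}
Write $T=T_1+\I\,T_2$. By~\eqref{w4}, $T^2$ is real, so $T_1$ and $T_2$
anticommute. The joint eigenspaces of $T_1^2$ and $T_2^2$ are then invariant under
$T_1$ and $T_2$. We call them \textit{blocks}.

\begin{lemma}\label{disc}
For each $x\in S^n$, all roots of
\begin{equation}\label{poly}
z^4+2T[x]z^2+2\gamma(x)z+T^2[x]
\end{equation}
lie in the disc $|z|<1$. If $W\ne0$ is a subspace invariant under $T_1$ and $T_2$
on which $\gamma=0$, $T_1^2=\alpha$ and $T_2^2=\beta$, then
$\sqrt\alpha+\sqrt\beta<1$.
\end{lemma}

\begin{proof}
On the null cone $X$ is the gradient of $\tilde G-bQ$. Its $z$-component $X_z$ is
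nonzero, because $X$ is null and nonzero. On $S^n\times S^1$ the
polynomial~\eqref{poly} equals $-z\overline{X_z}$. The Hamiltonian field of a binary
quartic with four distinct real zeros has index $-3$. By Lemma~\ref{lines}(b),
$-z\overline{X_z}$ therefore winds four times along the circle $|z|=1$ in a line of
$M$. This circle is homotopic to $\{x\}\times S^1$, which proves the first
statement.

Let $x\in W$ be a unit eigenvector of $T_1$. Then $|\alpha-\beta|=|T^2[x]|<1$, which
suffices if $\alpha=0$. If $\alpha>0$, then $T_2[x]=0$, and the roots of
$\zeta^2\pm2\sqrt\alpha\,\zeta+\alpha-\beta$ lie in the disc. These roots are
$\mp\sqrt\alpha+\sqrt\beta$ and $\mp\sqrt\alpha-\sqrt\beta$.
\end{proof}

\begin{proposition}\label{gamma}
The cubic $\gamma$ is zero.
\end{proposition}

\begin{proof}
Let $\gamma^{(d)}$ be the part of $\gamma$ of degree $d$ on $E_+$ and degree $3-d$
on $E_-$. For $i+j$ even, $2\Pi_{ij}$ is the sum of $J_{ij}$ and the projection onto
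$E_+$. So Lemma~\ref{expansion} gives
\[
D_{J_{ij}}\gamma^{(d)}_{ij}=(2-d)\gamma^{(d)}_{ij}.
\]
Now $J_{i,j+2}=-J_{ij}$, while $\gamma_{ij}$ and $\pm\gamma_{i,j+2}$ are the real and
imaginary parts of $\sigma_i\tau_j\gamma$. Hence $\gamma^{(0)}=0$, and
$D_{J_{ij}}\gamma^{(2)}=0$ for $i+j$ even.

Since $\gamma$ vanishes on $E_-$, Lemma~\ref{disc} shows that $T$ has operator norm
less than $1$ on $E_-\otimes\C$. Write $\gamma^{(2)}=\omega(e_+)\cdot e_-$, with
$\omega$ taking values in $E_-\otimes\C$. The restriction of $T$ to $E_+$ is a
combination of the $J_{ij}$ with $i+j$ even, so it contributes nothing to
$D_T\gamma^{(2)}$. Thus~\eqref{w3} gives $T\omega=\bar\omega$, and so $\omega=0$.
Interchanging $E_+$ and $E_-$ gives $\gamma^{(3)}=\gamma^{(1)}=0$.
\end{proof}

We now have $\sqrt\alpha+\sqrt\beta<1$ on every block. So the polynomial
\[
\chi(s)=\alpha(1-s)+\beta s-s(1-s)
\]
has two distinct roots $\lambda,\mu\in[0,1]$, which we call the \textit{roots of the
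block}. They satisfy
\begin{equation}\label{roots}
\alpha=\lambda\mu,\qquad\beta=(1-\lambda)(1-\mu).
\end{equation}

\begin{proposition}\label{common}
Either all blocks have the same larger root, or all have the same smaller root.
\end{proposition}

\begin{proof}
Let $W,W'$ be distinct blocks, with eigenvalues $(\alpha,\beta)$ and
$(\alpha',\beta')$. We first show that they have a common root. For
$a'=a-\frac12T_1[x]^2+\frac12T_2[x]^2$, equation~\eqref{w2} becomes
\[
D_{T_1}a'=T_1[x]\,(I-2T_2^2)[x],\qquad D_{T_2}a'=-T_2[x]\,(I-2T_1^2)[x].
\]
Take the parts of bidegree $(2,2)$ on $W\oplus W'$. They lie in
$\operatorname{Sym}(W)\otimes\operatorname{Sym}(W')$. On each factor $D_{T_k}$ acts by
$Y\mapsto T_kY+YT_k$, which is self-adjoint for the trace inner product. Normalize
this inner product so that $|I|=1$, and let $s-\frac12$ be the inner product of $a'$
with $I\otimes I$. Pairing the $k$th equation with $T_k\otimes I-I\otimes T_k$ gives
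\begin{align*}
(2s-1)(\alpha-\alpha')&=\alpha(1-2\beta')-\alpha'(1-2\beta),\\
(2s-1)(\beta-\beta')&=-\beta(1-2\alpha')+\beta'(1-2\alpha).
\end{align*}
In the first line we have dropped a multiple of
$(\beta-\beta')\operatorname{tr}T_1|_W\operatorname{tr}T_1|_{W'}$. This is zero, since
$T_1$ is traceless on any block where $T_2\ne0$. The second line is similar. With
$\Delta\alpha=\alpha-\alpha'$ and $\Delta\beta=\beta-\beta'$, the two equations are
\[
(1-s-\beta)\Delta\alpha+\alpha\,\Delta\beta=0,\qquad
\beta\,\Delta\alpha+(s-\alpha)\Delta\beta=0.
\]
Their determinant is $-\chi(s)$. So $s$ is a root of $W$, and by symmetry of $W'$.

Let the roots be $\lambda,\mu$ for $W$ and $\lambda,\mu'$ for $W'$. Suppose that
$\mu<\lambda<\mu'$. Write $\lambda=\cos^2\vartheta$. By~\eqref{roots},
$A=T_1/\cos\vartheta+T_2/\sin\vartheta$ is an involution of $W\oplus W'$. We can
arrange that it has the eigenvalue $-1$ on both blocks. Indeed, $A$ is traceless on a
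block unless $T_1$ or $T_2$ vanishes there. If $T_1|_W=0$ we use the choice of the
sign of $\sin\vartheta$, and if $T_2|_{W'}=0$ that of $\cos\vartheta$. So there is a
unit vector $x=w+w'\in W\oplus W'$ with $Ax=-x$ and
$\mu|w|^2+\mu'|w'|^2=\lambda$. Then $T_1^2[x]=\lambda^2$, $T_2^2[x]=(1-\lambda)^2$,
and
\[
T_1[x]=-\tfrac12(T_1A+AT_1)[x]=-\cos^3\vartheta,\quad
T_2[x]=-\sin^3\vartheta,\quad T^2[x]=\cos2\vartheta.
\]
It follows that~\eqref{poly} vanishes for $z^2=e^{\I\vartheta}$, contrary to
Lemma~\ref{disc}.

Thus any two blocks share their larger root or share their smaller root. If some two
have different larger roots, then they share their smaller root, and every other block
must share it too.
\end{proof}

Rotating $z$ by $\pi/4$ and changing the sign of $G$ preserves the
form~\eqref{fourier}. It interchanges $T_1^2$ and $T_2^2$, and replaces each root $s$
by $1-s$. So we may assume that all blocks have the same larger root
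$\lambda\in(0,1]$. Put
\[
U=T_1/\lambda,\qquad B=I-U^2,\qquad c=\sqrt{(1-\lambda)/\lambda}.
\]
On each block $U^2=\mu/\lambda<1$. If $c=0$, then $T_2=0$, and we put $P=0$. If $c>0$,
then $(T_2/\lambda c)^2=B+c^2$ by~\eqref{roots}. So
$T_2=\lambda c\,(B+c^2)^{1/2}P$ for a symmetric involution $P$ which anticommutes with
$U$. Define $q_1,q_2$ by~\eqref{G}. Comparing the coefficients of $z^4$ and $z^2$, we
obtain
\begin{equation}\label{normalform}
-\frac2\lambda\,G\equiv\Theta(x)+q_2^2-q_1^2
\end{equation}
for some real quartic $\Theta$ on $\R^{n+1}$.

\section{The construction}

In this section $U$ and $P$ are any anticommuting symmetric matrices with
$B=I-U^2>0$, and either $P^2=I$, $c\ge0$, or $P=0$, $c=0$. Put $C=(B+c^2)^{1/2}P$. Given
a quartic $\Phi$ on $\R^{n+1}$, let
\[
\Psi=\Phi-P[x]^2,\qquad\Theta(x)=\Psi(B^{1/4}x),
\]
so that~\eqref{G} reads $G=\Theta+q_2^2-q_1^2$. The gradients of $q_1$ and $q_2$ are
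orthogonal. Their squares are $4(Q-B[x])$ and, unless $q_2=0$ identically,
$4(B[x]+c^2Q)$. Hence
\begin{equation}\label{identity}
\begin{aligned}
\langle\nabla G,\nabla G\rangle&-16B[x]G-16Q\,(q_1^2+c^2q_2^2)\\
&=|\nabla\Theta|^2-16B[x]\Theta+8q_2D_C\Theta-8q_1D_U\Theta.
\end{aligned}
\end{equation}

\begin{lemma}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item[(i)] $|\nabla\Theta|^2=16B[x]\Theta$ and $D_U\Theta=D_C\Theta=0$.
\item[(ii)] $|\nabla\Psi|^2=16|x|^2\Psi$ and $D_U\Psi=D_P\Psi=0$.
\item[(iii)] $|\nabla\Phi|^2=16|x|^2\Phi$, $D_U\Phi=0$ and $D_P\Phi=4|x|^2P[x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $A$ with $D_A\Psi=0$ form a Lie algebra, and $[U,[U,P]]=4U^2P$. So if it
contains $U$ and $P$, it contains the product of $P$ with any function of $U^2$. The
same holds for $\Theta$, $U$ and $C$. As $B$ commutes with all these matrices, the
linear conditions in (i) and (ii) are equivalent. They imply
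$D_U\nabla\Theta=-U\nabla\Theta$. Applying $D_U$ an even number of times to the first
equation in (i) therefore gives $A[\nabla\Theta]=16(AB)[x]\Theta$ for every function
$A$ of $U^2$. The choice $A=B^{-1/2}$ yields (ii). In the same way (ii) gives
$A[\nabla\Psi]=16A[x]\Psi$, and $A=B^{1/2}$ yields (i). The equivalence of (ii) and
(iii) follows by substituting $\Phi=\Psi+P[x]^2$.
\end{proof}

\begin{lemma}\label{admissible}
Let $\Phi=\frac12(|x|^4-F)$ come from an isoparametric family with $g=4$, and let
$A,A'$ be symmetric matrices. Then $D_A\Phi=0$ if and only if $A[x]=0$ on $M_-$, and
$D_{A'}\Phi=4|x|^2A'[x]$ if and only if $A'[x]=0$ on $M_+$. Any two such matrices
$A,A'$ anticommute.
\end{lemma}

\begin{proof}
The planes of the normal great circles cover $\R^{n+1}$, and $\nabla\Phi$ is tangent
to them. Each has an orthonormal basis $x',x''\in M_-$ with
$\Phi(rx'+sx'')=(r^2-s^2)^2$. There
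$D_A\Phi=4(r^2-s^2)(r^2A[x']-s^2A[x''])$, which gives the first statement. The second
is the first applied to $-F$. At $x\in M_-$ the vector $Ax$ is normal to the cone over
$M_-$. The vector $A'x$ is tangent to this cone, since its flow preserves $|x|^4-\Phi$.
So $(AA'+A'A)[x]$ vanishes on $M_-$, and likewise on $M_+$. It thus vanishes in four
directions in each normal plane, and so identically.
\end{proof}

\begin{proposition}\label{deform}
Assume the conditions of Lemma~\ref{equiv}. For $0\le s\le1$, let $G_s$ be the
quartic~\eqref{G} formed from $(\Phi,sU,P,sc)$, and let $Z_s\subset\Q$ be its zero
set. Suppose that for one value of $s$, the set $Z_s$ is a Lie image of the front of a
compact, connected, embedded proper Dupin hypersurface with $g=4$. Then for small
$\delta>0$ and $t(s)=\frac12\arctan(sc)+\delta$, the sets
\[
M_s=\{x\in S^n:G_s(x,e^{\I t(s)})=0\},\qquad0\le s\le1,
\]
form a smooth family of such hypersurfaces. Up to a rotation of $z$, the front of
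$M_s$ is $Z_s$.
\end{proposition}

\begin{proof}
When $s$ is fixed we omit it from the notation. By~\eqref{identity}, $G-B[x]Q$ is
normalized. At a singular point $k=(x,z)$ of $Z$, let $\nabla G=\eta k$. The
$z$-component of this equation gives $\eta^2=16(q_1^2+c^2q_2^2)$. The gradient
of~\eqref{identity} then gives $6\eta^2=16B[x]\eta+2\eta^2$. So $\eta$ is $0$ or
$4B[x]$, and for the normalized quartic
\begin{equation}\label{eps}
\epsilon=\eta-2B[x]=\pm2B[x]\ne0.
\end{equation}

\textit{The singular sets.} The family $G_s$ is analytic in $s$. Near a singular point
of $Z_{s_0}$, the splitting lemma gives coordinates $(\xi,w)$ on $\Q$, depending
analytically on $s$, in which $G_s$ is the sum of a nondegenerate quadratic form in
$\xi$ and a function $h(w,s)$ with $h(w,s_0)=O(|w|^3)$. The identity in the proof of
Lemma~\ref{lines}(c) holds for all $s$. Setting $\xi=0$ in it shows that $h$ lies in
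the square of the ideal generated by the components of $\partial_wh$. Give $w$ weight
$1$ and $s-s_0$ weight $3$. If $h\neq0$, its order $d$ satisfies $d\ge3$ and
$d\ge2(d-1)$, which is impossible. So $h=0$.

The singular sets of the $Z_s$ are therefore the fibers of a smooth bundle over
$[0,1]$. Their tangent spaces are the kernels of the Hessians, and these are
nondegenerate subspaces by Lemma~\ref{lines}(c). For the given value of $s$ the
singular set is known from Lemma~\ref{nonzero}. It follows that for every $s$ it
consists of four compact connected spacelike submanifolds $N_j(s)$, of codimensions
$m_j+2$, where $\sum m_j=n-1$.

\textit{The lines.} Let $\xi$ be a null normal of $N_j(s)$ at $k$. By the normal form
just obtained, there is a curve $y(r)=k+r\xi+O(r^2)$ in the cone over $Z$, regular for
small $r\ne0$. Along it $X=-4\epsilon r\xi+O(r^2)$ modulo $y(r)$. So the invariant lines
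through $y(r)$ converge to the line $L$ spanned by $k$ and $\xi$. Thus $L$ is
invariant, and $k$ is a simple zero of $\phi_L$. By Lemma~\ref{lines}(b) and (c), $L$
is also a null normal at every other zero of $\phi_L$, so all the real zeros are
simple. By continuity in $s$ there are exactly four, one on each $N_l(s)$.

Hence the four bundles of null normals consist of the same lines. These form a compact
connected Legendre submanifold of the space of lines, depending smoothly on $s$. It has
four distinct curvature spheres, and the $j$th is constant along spheres of dimension
$m_j$. So it is proper Dupin with $g=4$.

\textit{The hypersurface.} We claim that $Z$ has no singular point $(x,e^{\I t})$ with
$t=\frac12\arctan c+\delta$. By Lemma~\ref{equiv}(i) we have $\Theta\ge0$, so
$|q_2|\le|q_1|$ on $Z$. At a singular point
$\partial_tG=4(q_1\sin2t+cq_2\cos2t)=0$. If $q_1\ne0$, this gives
$|\sin2t|\le c|\cos2t|$, which fails for our $t$.

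It remains to consider the set $q_1=q_2=0$. By compactness, it is enough to show that it
has no point with $2t=\arctan c$, and then one $\delta$ serves for all $s$. At such a
point, with $\varrho=\sqrt{1+c^2}$, we would have $U[x]=-1/\varrho$ and
$(U+C)[x]=-\varrho$. For $c=0$ this contradicts $U^2<I$. For $c>0$ we have
$(U+C)^2=\varrho^2$, so $(U+C)x=-\varrho x$. Taking the inner product with $Ux$ gives
$|Ux|^2=1$, the same contradiction. This proves the claim.

Each line meets the sphere $S^n\times\{e^{\I t}\}$ exactly once, and not at a curvature
sphere. So the Legendre submanifold is immersed in this sphere as a proper Dupin
hypersurface, and it is embedded by Lemma~\ref{lines}(a). Its front, rotated by $t$,
lies in $Z$, and equals $Z$ by Lemma~\ref{division}. The hypersurface is therefore $M_s$.
\end{proof}

\section{The classification theorem}

\begin{theorem}[Classification]\label{main}
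The compact, connected, embedded proper Dupin hypersurfaces in $S^n$ with four principal
curvatures are, up to Lie equivalence, exactly the $M(F,U,P,c)$ with admissible data.
Each $M(F,U,P,c)$ is isotopic, through such hypersurfaces, to a level hypersurface of $F$.
\end{theorem}

\begin{proof}
For $s=0$, the quartic of Proposition~\ref{deform} is $\Phi(x)-(\re z^2)^2$. With
$F=|x|^4-2\Phi$, its zero set $Z_0$ is given on $S^n\times S^1$ by
\begin{equation}\label{Z0}
F(x)=-\cos4t.
\end{equation}

Let the data be admissible. M\"unzner's equation $|\nabla F|^2=16|x|^6$ and
Lemma~\ref{admissible} show that $U$ and $P$ anticommute and that
Lemma~\ref{equiv}(iii) holds. Up to a rotation of $z$, the set~\eqref{Z0} is the front of
a level hypersurface of $F$. Proposition~\ref{deform} now shows that $M(F,U,P,c)$ is a
hypersurface of the required kind, and provides the isotopy.

Conversely, let $M$ be given. By~\eqref{normalform}, a Lie image of its front is the zero
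set of $G=\Theta+q_2^2-q_1^2$. The left side of~\eqref{identity} vanishes on this set, and
the right side has $z$-degree at most $2$. By Lemma~\ref{division} the right side is
$\equiv0$. Its coefficients of $\re z^2$, $\im z^2$ and $1$ give
Lemma~\ref{equiv}(i). (If $c=0$, then $C=0$.) Define $\Phi$ by
$\Phi(x)=\Theta(B^{-1/4}x)+P[x]^2$. Proposition~\ref{deform} applies, this time starting
from $s=1$. It shows that $M$ is Lie equivalent to $M_1$, and that~\eqref{Z0} is the
rotated front of a compact proper Dupin hypersurface $M_0$ with $g=4$.

At the singular points of~\eqref{Z0} we have $\sin4t=0$. So the angles $\theta_j$ of $M_0$
are constant, and $M_0$ is isoparametric. By~\eqref{Z0}, along each normal great circle $F$
is the cosine of four times the distance to a focal point. Thus $F$ is the
Cartan-M\"unzner polynomial of $M_0$. By Lemmas~\ref{equiv} and~\ref{admissible} the data
$(F,U,P,c)$ are admissible, and $M_1=M(F,U,P,c)$.
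\end{proof}

The next result reduces the equivalence problem for these hypersurfaces to an orthogonal
one.

\begin{proposition}\label{unique}
An element of $O(V)$ which carries the zero set in $\Q$ of one admissible quartic~\eqref{G}
to that of another lies in $O(n+1)\times O(2)$. In particular, among the hypersurfaces with
$c=0$, the spectrum of $U^2$ is a Lie invariant.
\end{proposition}

\begin{proof}
By Lemma~\ref{division}, the zero set determines the normalized quartic up to a constant
factor and a multiple of $Q^2$. By~\eqref{eps}, it determines the form $B[x]$ on the singular
set, up to a positive constant. A quadratic form vanishing on the singular set vanishes on
each line of the hypersurface, and so is a multiple of $Q$. Thus the operator $B\oplus0$ on
$V$ is determined up to a factor and the addition of a scalar. Its only eigenspace containing
vectors with $Q<0$ is $\C$, which proves the first statement. If $c=0$, then $-G/2$ has the
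form~\eqref{fourier} with $T=U$. An element of $O(2)$ which preserves $\re z^4$ up to sign
changes this $T$ only by a power of $\I$.
\end{proof}

\begin{example}\label{examples}
In each case take $c=0$.

(a) Let $P_0,\dots,P_m$ be a Clifford system defining a family of FKM-type, and take
$\Phi=|x|^4-\sum P_k[x]^2$ and $U=\mu P_0$, $|\mu|<1$. Then $M_-$ is the Clifford-Stiefel
manifold. As $\exp(rP_0)$ preserves $\Phi$, we have $\Phi(B^{1/4}x)=\Phi((I+U)^{1/2}x)$. So the
zero set of $G(x,1)$ is the radial projection of $(I+U)^{-1/2}M_-$. These are the examples of
Pinkall and Thorbergsson~\cite{PT}.

(b) With the other sign, $\Phi=\sum P_k[x]^2$, we have $D_U\Phi=0$ for every symmetric $U$
which anticommutes with all the $P_k$. For instance, on $\R^l\oplus\R^l$, $l\ge3$, take
\[
\Phi=(|x'|^2-|x''|^2)^2+4(x'\cdot x'')^2,\qquad U[x]=2Kx'\cdot x'',
\]
where $K$ is any skew-symmetric matrix of norm less than $1$. By Proposition~\ref{unique}, the
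singular values of $K$ are Lie invariants. We obtain a family of inequivalent hypersurfaces in
$S^{2l-1}$, with multiplicities $(1,l-2)$, depending on $\lfloor l/2\rfloor$ parameters.

(c) The homogeneous families $(2,2)$ and $(4,5)$ lie in the unit spheres of $\Lambda^2\R^5$ and
$\Lambda^2\C^5$. One focal submanifold consists of the decomposable unit bivectors. Take it as
$M_-$, and let $U[x]$ be a small nonzero multiple of the real part of a Pl\"ucker quadric. We
obtain compact proper Dupin hypersurfaces with these multiplicities which are not Lie
equivalent to isoparametric ones.
\end{example}

\begin{remark}
The compact case $g=4$ of~\cite{Lie} can be recovered as follows. If $\psi$ is constant, then
any point can serve as $p_0$, and by Proposition~\ref{unique} the $z$-plane found in \S6 does
not depend on the choice. In these coordinates $\theta_{j+2}=\theta_j+\pi/2$ on every line, and
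$\psi=\sin^2(\theta_2-\theta_1)$. So the four forms $d\theta_j$ coincide. Since $d\theta_j$
vanishes on $\mathcal T_j$, the angles are constant.
\end{remark}

\begin{remark}
Our argument does not cover $g=6$. There are then three independent Lie curvatures, and
Proposition~\ref{grid} would require a common critical point.
\end{remark}

\end{document}
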